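\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\na{\nabla}
\def\cE{{\mathcal E}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cZ{{\mathcal Z}}
\def\cH{{\mathcal H}}
\def\bh{{\mathbf h}}
\def\by{{\mathbf y}}
\def\bphi{{\boldsymbol\varphi}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title[Vortex lines in rotating condensates]{The motion of vortex lines in rotating
Bose--Einstein condensates with anisotropic confinement}
\author{Claude}
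\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Thomas--Fermi limit of the three-dimensional Gross--Pitaevskii equation in an
anisotropic harmonic trap rotating about an arbitrary axis. We derive the law of motion for vortex
lines predicted by Svidzinsky and Fetter. The lines may end on the surface of the condensate, where
the density vanishes and the law is singular. For all data of logarithmic energy and for all times,
the vorticity converges along subsequences to a weak solution with a nonnegative defect stress.
Smooth solutions exist locally in time and are unique among weak solutions of the same energy, so
that all well-prepared vortex lines follow them. In a flat trap, the dynamics reduces to that of a
planar point vortex, with an error of the order of the aspect ratio.
\end{abstract}

\maketitle

\section{Introduction and main result}

This paper concerns the motion of \emph{quantized vortex lines} in a rotating Bose--Einstein
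condensate held in an \emph{anisotropic harmonic trap}. For weak interaction and strong confinement,
M\'ehats and Sparber \cite{MS} reduced the dynamics of such a condensate to models in one or two
dimensions; see \cite{BLM} for stronger interaction without rotation. Vortices are usually observed
in the opposite, Thomas--Fermi, regime. There the condensate fills an ellipsoid, and a vortex is a
thin line which crosses it from surface to surface, bends and precesses. Svidzinsky and Fetter
\cite{SF} found the law of this motion by matched asymptotics. Our purpose is to prove it.

We write the \emph{Gross--Pitaevskii equation} on $\RR^3$, in the rotating frame, as
\begin{equation}\label{GP}
iL\pa_t\psi^\eps=-\Delta\psi^\eps+iL\,\Omega\cdot(x\wedge\na)\psi^\eps
+\frac1{\eps^2}\big(|\psi^\eps|^2-\rho\big)\psi^\eps,
\end{equation}
where
\[
L=|\log\eps|,\qquad \rho(x)=1-a_1x_1^2-a_2x_2^2-a_3x_3^2 .
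\]
The numbers $a_j>0$ and the vector $\Omega\in\RR^3$ are arbitrary and fixed, and $\eps\to0$. This is
the usual dimensionless cubic equation, with trap frequencies $\sqrt{a_j}$, coupling constant of
order $\eps^{-5/2}$ and angular velocity $\eps L\Omega/2$, when length is measured in units of
$\eps^{-1/2}$ and time in units of $2/(\eps L)$. The angular velocity has the order of magnitude at
which the first vortex becomes energetically favorable. The condensate occupies the ellipsoid
$D=\{\rho>0\}$, whose outer normal we call $\nu$. We set $\rho_\pm=\max(\pm\rho,0)$.

A rotating anisotropic trap drives a large irrotational flow, which we remove by a quadratic phase,
as in \cite{SF,AR}. Let
\[
b=\Big(\frac{\Omega_1}{a_2+a_3},\frac{\Omega_2}{a_1+a_3},\frac{\Omega_3}{a_1+a_2}\Big),
\qquad W=b\wedge\na\rho .
\]
The linear field $W$ satisfies $\dv W=0$, $W\cdot\na\rho=0$ and $\curl W=-2\Omega$. Hence
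$W+\Omega\wedge x=\na\Theta$ for a harmonic quadratic form $\Theta$. The function
$u^\eps=e^{-iL\Theta/2}\psi^\eps$ has the same density and vortices as $\psi^\eps$, and solves
\begin{equation}\label{eq:u}
iL(\pa_tu^\eps+W\cdot\na u^\eps)=-\Delta u^\eps+\frac1{\eps^2}(|u^\eps|^2-\rho)u^\eps+L^2Qu^\eps,
\end{equation}
with $Q=\frac14|\na\Theta|^2-\frac12(\Omega\wedge x)\cdot\na\Theta$.

We work in $\Sigma^1=\{u\in H^1(\RR^3):|x|u\in L^2\}$. The current and the \emph{vorticity} of $u$ are
\[
j(u)=\IM(\bar u\na u),\qquad J(u)=\frac1{2\pi}\curl\frac{j(u)}\rho\quad\text{in }D.
\]
Convergence of vorticities is always meant in the sense of distributions in $D$. We put
\[
G_\eps(u)=\int_{\RR^3}\frac12|\na u|^2+P_\eps(u),\qquad
P_\eps(u)=\frac{(|u|^2-\rho_+)^2+2\rho_-|u|^2}{4\eps^2}.
\]
Up to a constant, the conserved energy of \eqref{GP} is
\[
E_\eps(u)=G_\eps(u)+\frac L2\int W\cdot j(u)+\frac{L^2}2\int Q\,(|u|^2-\rho_+).
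\]
A vortex line $\gamma$ contributes about $\pi L\int_\gamma\rho\,d\ell$ to $G_\eps$. The boundary
layer at $\pa D$ contributes an amount of the same order, namely $\pi Le_0$ with
\[
e_0=\frac1{12\pi}\int_{\pa D}|\na\rho|\,d\cH^2 .
\]

\medskip
We now describe the limit model. A \emph{configuration} is a finite union of disjoint, smooth,
embedded, oriented curves in $\overline D$. Each of them is either a closed curve in $D$, or an arc
which meets $\pa D$ exactly at its endpoints, and does so orthogonally. With $\tau$ the unit tangent
and $\kappa=\pa_\ell\tau$ the curvature vector, the \emph{Svidzinsky--Fetter law} is
\begin{equation}\label{law}
\pa_t\gamma=\tau\wedge\Big(\kappa-\frac{\na\rho}{\rho}\Big)+W\qquad\text{modulo multiples of }\tau .
\end{equation}
Orthogonality is what keeps the right-hand side bounded. A \emph{smooth solution} is a family of
configurations satisfying \eqref{law}, with a regular parametrization that is smooth in both
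variables up to the endpoints.

Lines may collide, reconnect or leave the condensate, so we also need weak solutions. Let $\cC$ be
the set of vector measures $J=\theta\tau\,\cH^1|_\Gamma$ on $D$ such that $\Gamma$ is
$1$-rectifiable with unit tangent $\tau$, the multiplicity $\theta$ takes positive integer values,
$\dv J=0$ in $D$, and $\int\rho\,d|J|<\infty$. A configuration $\gamma$ defines an element
$[\gamma]$ of $\cC$ with $\theta=1$. The line energy of Aftalion and Rivi\`ere \cite{AR} is
\[
\cE(J)=\int\rho\,d|J|-\frac12\int\rho^2\,b\cdot dJ .
\]
A \emph{test field} is a smooth vector field $Z$ on $\RR^3$ which is constant outside a compact set.
We associate with it
\[
Y_Z=\rho^{-1}\curl(\rho^2Z)=2\na\rho\wedge Z+\rho\curl Z .
\]
Thus $Y_Z\cdot\na\rho=-\rho\dv Y_Z$, the field $Y_Z$ is tangent to $\pa D$, and $W=Y_{-b/2}$.

A \emph{weak solution with energy $E_0$} is a family $J_t\in\cC$, with $\int\rho\,d|J_t|$ locally
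bounded in time, for which there is a measurable family $R_t$ of positive semidefinite
matrix-valued measures on $\RR^3$ with the following properties. For every test field $Z$, the
function $t\mapsto\int\rho^2Z\cdot dJ_t$ is locally Lipschitz, and for a.e.\ $t$
\begin{equation}\label{weak}
\begin{split}
\frac d{dt}\int\rho^2Z\cdot dJ_t
={}&\int\big[\na Y_Z:(I-\tau\otimes\tau)+(Y_Z\wedge W)\cdot\tau\big]\rho\,d|J_t|\\
&+\int\na Y_Z:dR_t .
\end{split}
\end{equation}
Moreover, writing $\|R_t\|=\tr R_t(\RR^3)$,
\begin{equation}\label{enineq}
\cE(J_t)+\tfrac13\|R_t\|\le E_0\qquad\text{for a.e. }t.
\end{equation}
The \emph{defect stress} $R_t$ therefore vanishes when the lines carry all the energy. It suffices to
check \eqref{weak} for compactly supported $Z$, since $\na Y_Z$ stays bounded when $Z$ is cut off at
a large radius.

A configuration is called \emph{admissible} if it satisfies the compatibility conditions at its
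endpoints that are necessary for a smooth solution. They are stated in Section \ref{sec:smooth}.

\begin{theorem}\label{main}
Let $a_1,a_2,a_3>0$ and $\Omega\in\RR^3$.

{\rm (i)} Admissible configurations are $C^1$-dense among all configurations, and each of them is the
initial value of a smooth solution of \eqref{law} on some time interval. If $\gamma$ is any smooth
solution on $[0,T]$, then $[\gamma_t]$ is the only weak solution on $[0,T]$ with initial value
$[\gamma_0]$ and energy $\cE([\gamma_0])$.

{\rm (ii)} Let $u^\eps$ solve \eqref{eq:u} with data $u_0^\eps\in\Sigma^1$ such that
$G_\eps(u^\eps_0)\le CL$. Then, for every $T>0$ and small $\eps$,
\[
\max_{t\in[0,T]}\big\||\psi^\eps(t)|^2-\rho_+\big\|_{L^2}\le C_T\,\eps\sqrt L .
\]
Every sequence $\eps\to0$ has a subsequence along which $J(u^\eps(t))\to J_t$ for all $t\ge0$, where
$J_t$ is a global weak solution with energy $E_0=\lim E_\eps(u_0^\eps)/(\pi L)-e_0$.
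\end{theorem}

The two parts together give the law of motion in its classical form.

\begin{corollary}\label{cor}
Let $\gamma$ be a smooth solution of \eqref{law} on $[0,T]$. Assume that
\begin{equation}\label{prepared}
J(u^\eps(t))\to[\gamma_t],\qquad \frac{G_\eps(u^\eps(t))}{\pi L}\to e_0+\int_{\gamma_t}\rho\,d\ell
\end{equation}
holds for $t=0$. Then it holds for all $t\in[0,T]$. Initial data satisfying this assumption exist for
every configuration $\gamma_0$.
\end{corollary}

The assumption says that the energy is minimal for the given lines, up to $o(L)$. Nothing is assumed
about symmetry or about the profile of the vortex cores. We do not obtain a rate in
\eqref{prepared}, and we do not claim that $R_t=0$ for general data.

\medskip
Let us compare this with earlier work. In a three-dimensional trap, Jerrard \cite{J07} justified the
static energy $\cE$. In two dimensions, the motion of point vortices in an inhomogeneous density was
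derived by Jerrard and Smets \cite{JS2d}. In three dimensions without trap, the expected law is the
binormal flow. It was derived for circles in \cite{J02}, nearly parallel filaments were treated in
\cite{JSpar}, and the mean-field regime of many lines in \cite{Se}. Recently del Pino, Juneman, Musso
and Wei \cite{DJMW} constructed, for every smooth closed embedded binormal flow, a family of
solutions which follows it. These dynamical results in three dimensions concern a constant
background density. We know of no earlier derivation of \eqref{law} for lines that reach the
surface of a trapped condensate.

The proof has to identify the limit of the stress $\RE(\na u^\eps\otimes\na\bar u^\eps)/(\pi L)$ up
to an error which is \emph{linear} in the excess energy, since a square root is useless in
Gronwall's lemma. On the vortex lines we obtain the form of the stress from the evolution equation
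itself, for any amount of excess energy (Proposition \ref{rigid}). The boundary layer carries a
stress of the same size, but we show that it does no work on the fields $Y_Z$ (Lemma \ref{layer}).

Several ideas are borrowed. Formula \eqref{weak} is modelled on the weak binormal flow of
\cite{J02,JSbin}, and our relative energy adapts that of \cite{JSbin} to the degenerate weight and
the rotation. Defect measures enter weak--strong uniqueness as in \cite{BDS}. Proposition
\ref{rigid} is in the spirit of the structure theorem of \cite{DR}, although its proof is different.
In the existence proof we estimate time derivatives first, as in \cite{DH}.

Section \ref{sec:cauchy} treats the Cauchy problems and proves Theorem \ref{main}(i). Section
\ref{sec:conv} proves Theorem \ref{main}(ii) and Corollary \ref{cor}. Section \ref{sec:flat} returns
to the question of \cite{MS} and reduces the vortex dynamics in a flat trap to two dimensions.

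\section{The Cauchy problems}\label{sec:cauchy}

\subsection{Smooth solutions of the limit model}\label{sec:smooth}
Let $V$ denote the right-hand side of \eqref{law}. Since $\rho$ vanishes at the endpoints and
$\curl(\rho^2b)=-2\rho W$, the first variation of $\cE$ at a configuration, in the direction $Y$, is
\[
\delta\cE[Y]=\int_\gamma\big(Y\cdot\na\rho+\rho\,\tau\cdot\pa_\ell Y-\rho\,(Y\wedge W)\cdot\tau\big)d\ell
=-\int_\gamma\rho\det(Y,V,\tau)\,d\ell .
\]
Hence \eqref{law} is equivalent to
\begin{equation}\label{ham}
\int_\gamma\rho\det(Y,\pa_t\gamma,\tau)\,d\ell=-\delta\cE[Y]\qquad\text{for all }Y.
\end{equation}
The choice $Y=\pa_t\gamma$ shows that $\cE$ is conserved. For $Y=Y_Z$ the left-hand side equals
$\frac d{dt}\int_\gamma\rho^2Z\cdot\tau\,d\ell$. So a smooth solution is a weak solution, with $R=0$.

The components of a configuration move independently, and we consider one of them. For an arc, let
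$\mathbb I=[0,1]$ and $w(s)=s(1-s)$. For a closed curve, let $\mathbb I=\RR/\mathbb Z$ and $w=1$. Take
a positively oriented tubular chart $\Psi:\mathbb I\times B\to\overline D$ around the curve, where $B$
is a small disc in $\RR^2=\mathbb C$. For an arc we require $\Psi(\{0,1\}\times B)\subset\pa D$. The
measure $\rho\,dx$ pulls back to $w(s)f(s,y)\,ds\,dy$ with $f$ smooth and positive. Replacing the
first coordinate of $y$ by the primitive of $f$ in that variable, we may assume $f=1$.

The energy of the curve $s\mapsto\Psi(s,y(s))$ is $\int w\,\Lambda(s,y,y')\,ds$, where
\[
\Lambda(s,y,p)=\frac{\rho(\Psi)}{w}\Big(|v|-\frac{\rho(\Psi)}2\,b\cdot v\Big),
\qquad v=\pa_s\Psi+(\pa_y\Psi)p .
\]
The function $\Lambda$ is smooth up to the endpoints, and $\Lambda_{pp}$ is positive definite. At an
endpoint, $\Lambda_p=0$ means orthogonal contact. Equation \eqref{ham} becomes the quasilinear
Schr\"odinger equation
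\begin{equation}\label{graph}
i\pa_ty=\mathcal N(y):=-\frac1w\,(w\Lambda_p)'+\Lambda_y .
\end{equation}
Given a smooth $y_0:\mathbb I\to B$, formal differentiation of \eqref{graph} determines the functions
$y_k=\pa_t^ky(0)$ away from the endpoints. We call $y_0$ \emph{admissible} if all $y_k$ extend
smoothly to $\mathbb I$. A configuration is admissible if each component is the graph of an
admissible function in some chart as above. For closed curves this is no restriction.

\begin{proposition}\label{exist}
If $y_0$ is admissible, then \eqref{graph} has a solution $y\in C^\infty([0,T]\times\mathbb I)$ for
some $T>0$, with $y(0)=y_0$ and with $\Lambda_p=0$ at the endpoints. Admissible configurations are
$C^1$-dense among all configurations.
\end{proposition}

\begin{proof}
For a function $h$ on $\mathbb I$ write $\bh=(h,h')$, $\|h\|_0^2=\int w|h|^2ds$ and
$\|h\|_1=\|\bh\|_0$. An integration by parts gives $\int|h|\,ds\le C\|h\|_1$. We denote by
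$\na\Lambda$ the gradient in $(y,p)$ and by a dot the real scalar product.

\smallskip\noindent
\emph{Step 1: approximation.} By Borel's lemma there is a smooth $y^*$ with $\pa_t^ky^*(0)=y_k$ for
all $k$. Then $g=w(\mathcal N(y^*)-i\pa_ty^*)$ is smooth and vanishes to infinite order at $t=0$. For
even $N$, let $V_N$ be the complex space of continuous piecewise affine functions on the uniform mesh
of size $1/N$. Let $h(t)\in V_N$ solve $h(0)=0$ and
\begin{equation}\label{fe}
\int w\,i\pa_th\cdot\varphi=\int w\big[\na\Lambda(s,\by^*+\bh)-\na\Lambda(s,\by^*)\big]\cdot\bphi
+\int g\cdot\varphi
\end{equation}
for all $\varphi\in V_N$. This is an ordinary differential equation, and all $h_k=\pa_t^kh$ vanish at
$t=0$. For $k\ge1$,
\begin{equation}\label{fek}
\int w\,ih_{k+1}\cdot\varphi=a(h_k,\varphi)+l_k(\varphi),
\end{equation}
where
\[
a(h_k,\varphi)=\int w\,\na^2\Lambda(s,\by^*+\bh)\,\bh_k\cdot\bphi,\qquad
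l_k(\varphi)=\int w\,r_k\cdot\bphi+\int\pa_t^kg\cdot\varphi .
\]
Here $r_k$ is a sum of smooth functions of $(t,s,\bh)$ multiplied by products
$\bh_{j_1}\cdots\bh_{j_n}$, with $n\ge0$, $1\le j_i\le k-1$ and $\sum j_i\le k$.

\smallskip\noindent
\emph{Step 2: two estimates.} Suppose that $\|\bh_1\|_\infty\le1$ on $[0,T]$, so that
$\|\bh\|_\infty\le T$. For small $T$, the function $y^*+h$ stays in a fixed compact subset of $B$.
The symmetric forms $a$ and $\pa_ta$ are then bounded for $\|\cdot\|_1$, and
$a(\varphi,\varphi)\ge c\|\varphi\|_1^2-C\|\varphi\|_0^2$. Taking $\varphi=h_{k+1}$ and
$\varphi=ih_k$ in \eqref{fek} gives
\begin{align*}
\frac d{dt}\Big(\frac12a(h_k,h_k)+l_k(h_k)\Big)&=\frac12(\pa_ta)(h_k,h_k)+(\pa_tl_k)(h_k),\\
\frac12\frac d{dt}\|h_k\|_0^2&=a(h_k,ih_k)+l_k(ih_k).
\end{align*}
We integrate both identities and bound $r_k$ by the time integral of $\pa_tr_k$. With constants
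independent of $N$, we obtain
\begin{equation}\label{en}
\|h_k(t)\|_1^2\le C_k+C_k\int_0^t\big(\|h_k\|_1^2+\|\pa_tr_k\|_0^2\big)\,dt'.
\end{equation}

The second estimate is
\begin{equation}\label{ell}
\|\bh_k\|_\infty\le C_kX_k,\qquad X_k=1+\|h_{k+1}\|_0+\|h_k\|_1+\|r_k\|_\infty .
\end{equation}
To prove it for an arc, take a mesh interval $[s_0,s_1]\subset[0,\frac12]$, on which $h_k'=\lambda e$
with $\lambda\ge0$ and $|e|=1$. Test \eqref{fek} with the function which equals $-e$ on $[0,s_0]$,
vanishes on $[s_1,1]$, and is affine in between. The mean of $w$ on $[s_0,s_1]$ lies between $s_1/4$
and $s_1$, so the term containing $\Lambda_{pp}$ is at least $cs_1\lambda$. Since
$\int_0^{s_1}w\le s_1^2$, all other terms are at most $C_ks_1(\|h_k\|_\infty+X_k)$. The interval
$[\frac12,1]$ is symmetric. For a closed curve, use instead $\varphi$ with $|\varphi|\le1$ and
$\varphi'=(N\mathbf 1_{[s_0,s_1]}-1)e$. In both cases
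$\|h_k'\|_\infty\le C_k(\|h_k\|_\infty+X_k)$. Now \eqref{ell} follows from
$\|h_k\|_\infty\le\eta\|h_k'\|_\infty+C_\eta\|h_k\|_0$ with small $\eta$.

\smallskip\noindent
\emph{Step 3: uniform bounds.} Let $K\ge1$ and $T\le K^{-4}$. As long as $t\le T$ and
$\|\bh_2\|_\infty\le K$, Step 2 applies and $\|\pa_tr_3\|_0\le C(K^2+\|h_3\|_1)$. By \eqref{en},
$\|h_3\|_1$ and hence $\|h_2\|_1$ are bounded independently of $K$. So is $\|r_2\|_\infty$. Thus
\eqref{ell} gives $\|\bh_2\|_\infty\le C_0$ with $C_0$ independent of $K$. The choice $K=C_0+1$ yields
a solution of \eqref{fe} with these bounds on an interval $[0,T]$ independent of $N$.

Let $k\ge4$, and suppose that $\|h_{k-1}\|_1$ and $\|\bh_j\|_\infty$, $j\le k-2$, are bounded on
$[0,T]$. Each product in $\pa_tr_k$ has total order at most $k+1<2(k-1)$, so it has at most one
factor of order $\ge k-1$. Hence $\|\pa_tr_k\|_0\le C_k(1+\|h_k\|_1)$. Now \eqref{en} bounds
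$\|h_k\|_1$, and \eqref{ell} bounds $\|\bh_{k-1}\|_\infty$. By induction, all $\|\bh_k\|_\infty$ are
bounded on $[0,T]$, uniformly in $N$.

\smallskip\noindent
\emph{Step 4: the limit.} A subsequence of the solutions $h^N$ converges uniformly, with all time
derivatives, to some $h$. For fixed $t$, test \eqref{fe} with $h^N-\pi_Nh$, where $\pi_N$ is
interpolation on the mesh. Since $(\pi_Nh)'\to h'$ in $L^2$ and $(h^N)'\rightharpoonup h'$, we find,
with $y^N=y^*+h^N$ and $y=y^*+h$,
\[
\int w\big[\Lambda_p(s,y^N,(y^N)')-\Lambda_p(s,y^N,y')\big]\cdot(y^N-y)'\to0 .
\]
As $\Lambda_{pp}>0$, this gives $\|h^N-h\|_1\to0$. So $y$ solves \eqref{graph} in distributions, and
all $\pa_t^ky$ are Lipschitz. For an arc, $\Lambda_p$ is bounded and $w(0)=0$, whence
\[
\Lambda_p(s,y,y')=\frac1{w(s)}\int_0^sw\,(\Lambda_y-i\pa_ty).
\]
In particular $\Lambda_p=0$ at $s=0$. The operator on the right gains one derivative on
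$[0,\frac23]$, because the derivative of $s^{-1}\int_0^s\sigma q(\sigma)d\sigma$ is
$q(s)-\int_0^1\sigma q(\sigma s)d\sigma$. Also, $p\mapsto\Lambda_p$ is a diffeomorphism onto its
image. By induction on the number of $s$-derivatives, $y$ is smooth up to $s=0$. The other endpoint
and the closed case are treated in the same way.

\smallskip\noindent
\emph{Step 5: density.} Let an arc of a configuration be the graph of $y=0$, so that
$\Lambda_p(0,0,0)=0$. Insert a formal series $\sum_{n\ge2}c_ns^n$ into $(w\Lambda_p)'=w\Lambda_y$. The
constant terms agree, and the coefficient of $s^{n-1}$ expresses $n^2\Lambda_{pp}(0,0,0)c_n$ through
the previous coefficients. So a formal solution exists, and likewise at $s=1$. By Borel's lemma and a
cutoff, there are functions $y_0$, arbitrarily small in $C^1$, with these Taylor series. For them
$\mathcal N(y_0)$ vanishes to infinite order at the endpoints. By induction so does every $y_k$ with
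$k\ge1$, and $y_0$ is admissible.
\end{proof}

\subsection{Uniqueness among weak solutions}
For $J\in\cC$ and $f\in C^\infty(\overline D)$ we have
\begin{equation}\label{null}
\int\na(\rho^2f)\cdot dJ=0 .
\end{equation}
Indeed, $\dv J=0$ in $D$, and cutting off at $\rho\sim\lambda$ produces an error of at most
$C\int_{\rho\le2\lambda}\rho\,d|J|$, which tends to zero with $\lambda$.

\begin{lemma}\label{rel}
Let $J_t$ be a weak solution with energy $E_0$. Let $\xi\in C_c^\infty([0,T]\times\RR^3;\RR^3)$
satisfy $\xi\wedge\na\rho=0$ on $\pa D$. Then $Y=\rho^{-1}\curl(\rho\xi)$ is smooth. Put $U=Y+W$ and
\begin{gather*}
k(t,x,\tau)=|\tau|-\xi\cdot\tau,\qquad \cA=\pa_t+U\cdot\na_x+\big((\tau\cdot\na)U\big)\cdot\na_\tau,\\
F(t)=E_0-\int\Big(\rho\xi-\frac12\rho^2b\Big)\cdot dJ_t .
\end{gather*}
Then $F$ is Lipschitz and, for a.e.\ $t$,
\begin{align}
F&\ge\int k\,\rho\,d|J_t|+\tfrac13\|R_t\|,\label{Flow}\\
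F'&=\int(\cA k-k\dv U)\,\rho\,d|J_t|-\int\na U:dR_t .\label{Fder}
\end{align}
\end{lemma}

\begin{proof}
Inequality \eqref{Flow} is \eqref{enineq}. By the boundary condition, $\xi=f\na\rho+\rho Z_0$ with
$f$ and $Z_0$ smooth and compactly supported. Hence $\rho\xi=\rho^2Z+\na(\rho^2f/2)$ with
$Z=Z_0-\na f/2$, and $Y=Y_Z$. Formula \eqref{weak} extends to time-dependent test fields by
approximation with sums of products. Applying it to $Z-b/2$ and using \eqref{null}, we get
\begin{equation}\label{Fraw}
-F'=\int\big[\pa_t\xi\cdot\tau+\na U:(I-\tau\otimes\tau)+(U\wedge W)\cdot\tau\big]\rho\,d|J_t|
+\int\na U:dR_t .
\end{equation}
Recall that $U\cdot\na\rho=-\rho\dv U$, and note that $\curl(\rho\xi)\wedge U=\rho\,U\wedge W$. For
$|\tau|=1$ we therefore have
\begin{align*}
\cA(\rho|\tau|)&=-\rho\,\na U:(I-\tau\otimes\tau),\\
\cA(\rho\,\xi\cdot\tau)&=\big(\rho\,\pa_t\xi+\rho\,U\wedge W+\na(\rho\,\xi\cdot U)\big)\cdot\tau .
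\end{align*}
On $\pa D$ the field $\xi$ is normal and $U$ is tangent. So $\rho\,\xi\cdot U$ is $\rho^2$ times a
smooth function, and its gradient does not contribute, by \eqref{null}. The first integral in
\eqref{Fraw} is thus $-\int\cA(\rho k)\,d|J_t|$, which gives \eqref{Fder}.
\end{proof}

We shall use twice the following remark. Suppose that $k$ and its differential vanish on a
submanifold $\cZ$ to which the vector field $\cA$ is tangent. Then, for every partial derivative $\pa$,
\begin{equation}\label{second}
\cA k=0\quad\text{and}\quad \pa\cA k=\cA\pa k+[\pa,\cA]k=0\qquad\text{on }\cZ .
\end{equation}

\begin{proposition}\label{ws}
Let $\gamma$ be a smooth solution on $[0,T]$, and let $J_t$ be a weak solution with $J_0=[\gamma_0]$
and energy $E_0$. Then, for a.e.\ $t\in[0,T]$,
\[
\int\dist(x,\gamma_t)^2\rho\,d|J_t|+\|R_t\|\le C\big(E_0-\cE([\gamma_0])\big),
\]
with $C$ independent of the weak solution. If $E_0=\cE([\gamma_0])$, then $J_t=[\gamma_t]$ on $[0,T]$.
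\end{proposition}

\begin{proof}
Let $d=\dist(x,\gamma_t)$. We first construct $\xi$ as in Lemma \ref{rel} such that
\begin{equation}\label{calib}
\xi=\tau_\gamma\ \text{ on }\gamma_t,\qquad |\xi|\le1-cd^2\ \text{ in }\overline D .
\end{equation}
Near an endpoint, let $n=\pm\na\rho/|\na\rho|$, with the sign for which $n=\tau_\gamma$ at that
endpoint. Since $\rho$ has a simple zero there along the curve, $(\tau_\gamma-n)/\rho$ is smooth on
the curve. Extend it to a smooth field $\zeta(t,x)$. Then $n+\rho\zeta$ extends $\tau_\gamma$ and is
normal on $\pa D$. A partition of unity gives a global field $\xi_0$ with these two properties.

Prolong the arcs slightly beyond $\pa D$, and let $\tilde d$ be the distance to the prolonged curves.
Then $\tilde d^2$ is smooth near $\gamma_t$, and $\tilde d$ is comparable to $d$ in $\overline D$ by
transversality. In $\overline D$ we put $\xi=\chi(\tilde d^2)\xi_0/|\xi_0|$, where $\chi$ is smooth
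and supported near $0$, with $\chi(0)=1$ and $0\le\chi(r)\le(1-r)_+$. We extend $\xi$ smoothly to
$\RR^3$. This gives \eqref{calib}.

On $\gamma_t$ we have $\xi\wedge\curl\xi=\frac12\na|\xi|^2-(\xi\cdot\na)\xi=-\kappa$. Hence, modulo
$\tau_\gamma$,
\[
U=\curl\xi+\rho^{-1}\na\rho\wedge\xi+W=\pa_t\gamma .
\]
So the flow of $U$ transports the curves, and its differential transports their tangent vectors.
This means that $\cA$ is tangent to
\[
\cZ=\{(t,x,\lambda\tau_\gamma):x\in\gamma_t,\ \lambda>0\}.
\]
The function $k$ is nonnegative for $x\in\overline D$ and vanishes on $\cZ$. Its differential
therefore vanishes at interior points of $\cZ$. So \eqref{second} holds there, and by continuity on
all of $\cZ$.

For $|\tau|=1$ we have $2k=1-|\xi|^2+|\tau-\xi|^2$. By \eqref{calib}, $k$ controls the squared
distance from $(x,\tau)$ to the time slice of $\cZ$. Taylor's formula gives $|\cA k|\le Ck$. By
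Lemma \ref{rel}, $|F'|\le CF$, and $F(0)=E_0-\cE([\gamma_0])$. The estimate follows from Gronwall's
lemma and \eqref{Flow}.

If $F(0)=0$, then for a.e.\ $t$ the measure $J_t$ is carried by $\gamma_t$. Being divergence free, it
has a constant integer multiplicity on each component. Since $t\mapsto J_t$ is weakly continuous,
these multiplicities remain equal to $1$, and $J_t=[\gamma_t]$ for all $t$.
\end{proof}

Propositions \ref{exist} and \ref{ws} prove Theorem \ref{main}(i).

\subsection{The Gross--Pitaevskii equation}
For fixed $\eps$, equation \eqref{GP} is a defocusing, energy-subcritical Schr\"odinger equation with
quadratic potential and rotation. By \cite{AMS} it is globally well posed in $\Sigma^1$ and conserves
mass and energy. Higher weighted Sobolev regularity persists, cf.\ \cite[Section 2.2]{MS}. The same
then holds for \eqref{eq:u}. For a function $u=u^\eps$ we write
\[
m=|u|^2-\rho_+,\qquad S^\eps=\frac{\RE(\na u\otimes\na\bar u)}{\pi L},\qquad
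p^\eps=\frac{P_\eps(u)}{\pi L}.
\]
For a test field $Z$, define another one by $\tilde Z_i=W\cdot\na Z_i+Z\cdot\pa_iW$. Since
$W\cdot\na\rho=0$,
\begin{equation}\label{tilde}
\rho^2\tilde Z=\rho\,Y_Z\wedge W+\na(\rho^2Z\cdot W).
\end{equation}
Taking the curl, we find $Y_{\tilde Z}=(W\cdot\na)Y_Z-(Y_Z\cdot\na)W$.

\begin{lemma}\label{mom}
For every solution $u\in C(\RR;\Sigma^1)$ of \eqref{eq:u} and every test field $Z$,
\begin{equation}\label{momid}
\begin{split}
\frac d{dt}\,\frac1{2\pi}\int Y_Z\cdot j(u)={}&\frac1{2\pi}\int Y_{\tilde Z}\cdot j(u)
+\int\na Y_Z:(S^\eps+p^\eps I)\\
&-\frac1{4\pi L}\int|u|^2\Delta\dv Y_Z-\frac L{2\pi}\int m\,Y_Z\cdot\na Q .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
All the integrals are continuous on $\Sigma^1$, so we may take $u(t)$ in the Schwartz class. With
$n=|u|^2$ and $j=j(u)$, the local balance of momentum is
\begin{align*}
L\Big(\pa_tj+(W\cdot\na)j+\sum_kj_k\na W_k\Big)={}&-2\dv\RE(\na u\otimes\na\bar u)+\tfrac12\na\Delta n\\
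&-\eps^{-2}n\na(n-\rho)-L^2n\na Q .
\end{align*}
From $4\eps^2P_\eps=(n-\rho)^2-\rho_-^2$ we get $n\na(n-\rho)=2\eps^2\na P_\eps+\rho\na m$. Multiply by
$Y_Z/(2\pi L)$ and integrate. The terms $\rho\na m$ and $\rho_+\na Q$ drop out, because $\rho Y_Z$
and $\rho_+Y_Z$ are divergence free.
\end{proof}

\section{Proof of convergence}\label{sec:conv}

\subsection{Uniform estimates and compactness}
On $\{\rho>-1\}$ we use the Cauchy--Schwarz inequality, and elsewhere $1+|x|^2\le C\rho_-$. This gives
\begin{equation}\label{mbound}
\|m\|_{L^2}\le2\eps\,G_\eps(u)^{1/2},\qquad \int(1+|x|^2)|m|\le C\eps\,(1+G_\eps(u)).
\end{equation}

\begin{lemma}\label{unif}
Under the assumption of Theorem \ref{main}{\rm(ii)}, $G_\eps(u^\eps(t))\le C_TL$ for $t\in[0,T]$ and
small $\eps$.
\end{lemma}

\begin{proof}
Write $G(t)=G_\eps(u^\eps(t))$. For $Z=-b/2$ we have $Y_Z=W$ and $Y_{\tilde Z}=0$. By \eqref{momid}
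and \eqref{mbound}, the derivative of $L\int W\cdot j(u^\eps)$ is bounded by $C(1+G)$. Conservation
of $E_\eps$ then gives
\[
G(t)\le G(0)+C\int_0^t(1+G)\,dt'+C\eps L^2\big(1+G(0)+G(t)\big),
\]
and Gronwall's lemma applies.
\end{proof}

With \eqref{mbound}, this proves the density estimate in Theorem \ref{main}(ii).

We need two known facts on Jacobians. For $v\in H^1_{\rm loc}(D)$ let
$\mathcal Jv=\frac1{2\pi}\curl j(v)$ and $e_\eta(v)=\frac12|\na v|^2+\frac1{4\eta^2}(1-|v|^2)^2$.

\smallskip
(J1) (\cite[Theorem 2.1]{JSo}, applied on coordinate planes.) There are $C,\alpha>0$ such that, for
$X\in C_c^1(D;\RR^3)$ and $0<\eta<\frac12$,
\[
\Big|\int X\cdot\mathcal Jv\Big|\le C\Big(\frac{\|X\|_\infty}{|\log\eta|}+\eta^\alpha\|X\|_{C^1}\Big)
\Big(1+\int_{\operatorname{supp}X}e_\eta(v)\Big).
\]

(J2) (\cite{JSo,ABO} and \cite[Theorem 1]{SS}.) If $e_\eps(v^\eps)/L$ is bounded in
$L^1_{\rm loc}(D)$, then a subsequence of $\mathcal Jv^\eps$ converges to a divergence-free
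rectifiable vector measure $J$ with integer multiplicity and locally finite mass. Whenever
$\mathcal Jv^\eps\to J$, one has for $e,e'\in\RR^3$ and $0\le\varphi\in C_c(D)$
\[
\liminf\frac1{\pi L}\int\varphi\,\big(|\pa_ev^\eps|^2+|\pa_{e'}v^\eps|^2\big)
\ge2\int\varphi\,(e\wedge e')\cdot dJ .
\]

These are interior statements, and we must extend them to the surface. From now on
$\chi_\lambda=\chi(\rho/\lambda)$, where $\chi$ is smooth and nondecreasing, $\chi=0$ on
$(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\begin{lemma}\label{vort}
Let $u^\eps\in\Sigma^1$ be any sequence with $G_\eps(u^\eps)\le CL$. Then a subsequence of
$J(u^\eps)$ converges. If $J(u^\eps)\to J$, then $J\in\cC$,
$\int\rho\,d|J|\le\liminf G_\eps(u^\eps)/(\pi L)$, and
\begin{align}
\liminf\int\varphi\,(S^\eps e\cdot e+S^\eps e'\cdot e')&\ge2\int\varphi\rho\,(e\wedge e')\cdot dJ,
\label{lower}\\
\frac1{2\pi}\int Y_Z\cdot j(u^\eps)&\to\int\rho^2Z\cdot dJ,\label{upto}
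\end{align}
for $e,e',\varphi$ as in {\rm(J2)} and every test field $Z$.
\end{lemma}

\begin{proof}
Put $v^\eps=u^\eps/\sqrt\rho$ in $D$, so that $\mathcal Jv^\eps=J(u^\eps)$. The difference
$\na u^\eps-\sqrt\rho\,\na v^\eps$ is bounded in $L^2_{\rm loc}(D)$. Hence (J2) applies, and gives
compactness and \eqref{lower}. Taking $e,e'$ orthonormal, we see that every weak limit of
$\frac12\tr S^\eps$ dominates $\rho|J|$. This gives the mass bound, and $J\in\cC$.

For \eqref{upto}, fix a small dyadic number $\lambda_0$, and let $\lambda_*\in[1/L,2/L)$ be dyadic.
Write
\[
Z=\chi_{\lambda_0}Z+\sum_{\lambda_*\le\lambda<\lambda_0}(\chi_\lambda-\chi_{2\lambda})Z
+(1-\chi_{\lambda_*})Z,
\]
with a sum over dyadic $\lambda$. The contribution of the first term converges to
$\int\chi_{\lambda_0}\rho^2Z\cdot dJ$.

On the shell $\{\lambda\le\rho\le4\lambda\}$ we have
$|\na v^\eps|^2\le C\lambda^{-1}|\na u^\eps|^2+C\lambda^{-3}|u^\eps|^2$. By \eqref{mbound}, the
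integrals of $|u^\eps|^2$ and $(1-|v^\eps|^2)^2$ over this shell are at most $C\lambda^2$ and
$C\eps^2L^3$. So the integral of $e_{\sqrt\eps}(v^\eps)$ is at most $CL/\lambda$. By (J1) with
$X=\rho^2(\chi_\lambda-\chi_{2\lambda})Z$, the shell contributes at most
$C\lambda+C\eps^{\alpha/2}L^2$. There are $O(\log L)$ shells, which contribute at most
$C\lambda_0+o(1)$ in total.

The field $Y$ associated with the last term is bounded by $C(1+|x|)$ and supported in
$\{\rho\le4/L\}$. On this set $\int(1+|x|^2)|u^\eps|^2\le CL^{-2}$, by \eqref{mbound}. Its
contribution is thus at most $CL^{-1}\|\na u^\eps\|_{L^2}\to0$. We conclude by letting
$\lambda_0\to0$.
\end{proof}

The stress of the boundary layer is
\[
S_\pa=\frac1{6\pi}|\na\rho|\,\nu\otimes\nu\;\cH^2|_{\pa D},\qquad \tfrac12\tr S_\pa(\RR^3)=e_0 .
\]

\begin{lemma}\label{layer}
If $G_\eps(u^\eps)\le CL$, then for $e\in\RR^3$ and $0\le\varphi\in C_c^1(\RR^3)$,
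\[
\liminf\int\varphi\,S^\eps e\cdot e\ge\int\varphi\,d(S_\pa e\cdot e).
\]
Moreover, $\int\na Y_Z:dS_\pa=0$ for every test field $Z$.
\end{lemma}

\begin{proof}
Let $\lambda=\eps^{2/3}$ and $g=\chi_\lambda\pa_e\sqrt\rho$, extended by zero. In $D$,
\[
|\pa_eu^\eps|^2\ge2g\,\pa_e|u^\eps|-g^2
=(2\chi_\lambda-\chi_\lambda^2)\frac{|\pa_e\rho|^2}{4\rho}+2g\,\pa_e\big(|u^\eps|-\sqrt\rho\big).
\]
Multiply by $\varphi$ and integrate. By the coarea formula, the first term gives
\[
\frac L6\int_{\pa D}\varphi\,|\na\rho|\,(e\cdot\nu)^2\,d\cH^2+O(1).
\]
In the second term we integrate by parts, and use $|\na(\varphi g)|\le C\rho^{-3/2}$ and
$\big||u^\eps|-\sqrt\rho\big|\le|m|/\sqrt\rho$. It is at most
\[
C\|m\|_{L^2}\|\rho^{-2}\|_{L^2(\rho\ge\lambda)}\le C\eps\sqrt L\,\lambda^{-3/2}=C\sqrt L .
\]
This proves the lower bound.

Next, let $Y=Y_Z$ and apply $\na\rho\cdot\na$ to $Y\cdot\na\rho=-\rho\dv Y$. On $\pa D$, after
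division by $|\na\rho|$, we obtain
\[
|\na\rho|\,\na Y:\nu\otimes\nu+Y\cdot\na|\na\rho|=-|\na\rho|\big(\dv_{\pa D}Y+\na Y:\nu\otimes\nu\big).
\]
Thus $2|\na\rho|\,\na Y:\nu\otimes\nu=-\dv_{\pa D}(|\na\rho|Y)$. Since $Y$ is tangent to the closed
surface $\pa D$, the integral vanishes.
\end{proof}

\subsection{The stress on a moving line}
We now show that a symmetric stress which drives a rectifiable vorticity must be invariant under
rotations about the tangent.

\begin{proposition}\label{rigid}
Let $J_t\in\cC$ be weakly continuous in $t\in(0,T)$. Let $M_t$ and $N_t$ be measurable families of
measures on $D$, with values in symmetric matrices and in vectors respectively. Assume that the
masses of $J_t,M_t,N_t$ on compact subsets of $D$ are bounded uniformly in $t$, and that
\begin{equation}\label{constraint}
\frac d{dt}\int X\cdot dJ_t=\int\na\curl X:dM_t+\int\curl X\cdot dN_t
\end{equation}
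in distributions on $(0,T)$, for all $X\in C_c^\infty(D;\RR^3)$. Let $\mu=|J_t|\,dt$, and write
$M_t\,dt=\mathsf m\,\mu+M^s$ with $M^s$ singular with respect to $\mu$. Then there are scalar
functions $\alpha,\beta$ such that
\[
\mathsf m=\alpha\,(I-\tau\otimes\tau)+\beta\,\tau\otimes\tau\qquad\mu\text{-a.e.}
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a nonlinear test at small scales.} Fix $\zeta\in C_c^\infty(B_1;\RR^3)$ and an integer
$K\ge1$. Define $\Phi$ by $\Phi(0)=0$ and $\Phi'(\omega)=\max(-K,\min(\omega,K))$. Put
\[
\omega_r(t,x)=\frac1r\int\zeta\Big(\frac{y-x}r\Big)\cdot dJ_t(y).
\]
For $x$ in a compact subset of $D$ and small $r$, this function is Lipschitz in $t$, with
\[
\pa_t\omega_r=\frac1{r^3}\int(\na\curl\zeta)\Big(\frac{y-x}r\Big):dM_t(y)
+\frac1{r^2}\int(\curl\zeta)\Big(\frac{y-x}r\Big)\cdot dN_t(y).
\]
Multiply by $\varphi\,\Phi'(\omega_r)$, where $\varphi\in C_c^\infty((0,T)\times D)$, and integrate in
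$(t,x)$. The left-hand side becomes $-\iint\pa_t\varphi\,\Phi(\omega_r)$. This is $O(r^2)$, because
$|\Phi(\omega)|\le K|\omega|$ and $\omega_r=O(r^2)$ in $L^1_{\rm loc}$.

On the right we substitute $x=y-rz$. Since $\Phi'$ is bounded, the term with $N_t$ is $O(r)$, and
replacing $\varphi(t,y-rz)$ by $\varphi(t,y)$ also costs $O(r)$. Therefore
\begin{equation}\label{Br}
\iint\varphi\,B_r:dM_t\,dt\to0\qquad\text{as }r\to0,
\end{equation}
where
\[
B_r(t,y)=\int\Phi'\big(\omega_r(t,y-rz)\big)\,\na\curl\zeta(z)\,dz .
\]
The functions $B_r$ are continuous, and bounded independently of $r$.

\smallskip\noindent
\emph{Step 2: blow-up.} For each $t$, the rectifiable measure $J_t$ has an approximate tangent line
at $|J_t|$-a.e.\ point $y$. At such a point, for every $z$,
\[
\omega_r(t,y-rz)\to\theta\,\tau\cdot\bar\zeta(z),\qquad \bar\zeta(z)=\int_\RR\zeta(z+s\tau)\,ds .
\]
Hence, $\mu$-almost everywhere,
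\[
B_r\to B=\int_{\tau^\perp}\Phi'(\theta\,\tau\cdot\bar\zeta)\,\na\curl\bar\zeta\,d\cH^2 .
\]
By dominated convergence and \eqref{Br},
\[
\Big|\int\varphi\,B:\mathsf m\,d\mu\Big|\le C\int|\varphi|\,d|M^s|
\]
for all $\varphi$. So $|B:\mathsf m|\,\mu\le C|M^s|$. These two measures are mutually singular,
whence $B:\mathsf m=0$ $\mu$-a.e.

\smallskip\noindent
\emph{Step 3: conclusion.} Apply this to all $K$ and to a countable $C^2$-dense set of fields
$\zeta$. For large $K$ the truncation in $B$ is inactive. So, at $\mu$-a.e.\ point,
\begin{equation}\label{quad}
\int_{\tau^\perp}(\tau\cdot\bar\zeta)\;\mathsf m:\na\curl\bar\zeta\,d\cH^2=0,
\end{equation}
and by density this holds for all $\zeta$ at once. Choose coordinates with $\tau=e_3$. Then
$\bar\zeta$ is an arbitrary smooth field of $(z_1,z_2)$ supported in the unit disc, and
\begin{align*}
\mathsf m:\na\curl\bar\zeta={}&\big[(\mathsf m_{11}-\mathsf m_{22})\pa_1\pa_2
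+\mathsf m_{12}(\pa_2^2-\pa_1^2)\big]\bar\zeta_3\\
&+(\mathsf m_{13}\pa_1+\mathsf m_{23}\pa_2)(\pa_1\bar\zeta_2-\pa_2\bar\zeta_1).
\end{align*}
Take first $\bar\zeta_1=\bar\zeta_2=0$. By \eqref{quad}, the symmetric operator in brackets has zero
quadratic form. So it vanishes, that is, $\mathsf m_{11}=\mathsf m_{22}$ and $\mathsf m_{12}=0$. Since
the three components of $\bar\zeta$ are independent, \eqref{quad} then gives
$\mathsf m_{13}=\mathsf m_{23}=0$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}]
\emph{Step 1: compactness.} By Lemma \ref{unif}, Lemma \ref{vort} applies to $u^\eps(t_\eps)$ for any
bounded sequence $t_\eps\ge0$. So for each test field, $\int Y_Z\cdot j(u^\eps(t))$ is bounded on
$[0,T]$ as $\eps\to0$. The last two terms of \eqref{momid} tend to zero uniformly, by \eqref{mbound}.
Hence these functions of $t$ are uniformly Lipschitz.

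We extract a subsequence along which they converge locally uniformly for $Z$ in a countable dense
subset of $C_c^\infty(D;\RR^3)$. By Lemma \ref{vort}, $J(u^\eps(t))\to J_t\in\cC$ for every $t$, and
\eqref{upto} holds for all test fields. The mass $\int\rho\,d|J_t|$ is locally bounded, and the
functions $\int\rho^2Z\cdot dJ_t$ are locally Lipschitz.

Along a further subsequence, $E_\eps(u_0^\eps)/(\pi L)\to e_0+E_0$, and $S^\eps\,dx\,dt$ and
$p^\eps\,dx\,dt$ converge against compactly supported continuous functions. By Lemma \ref{unif},
their limits have the form $S_t\,dt$ and $p_t\,dt$, where $S_t\ge0$ and $p_t\ge0$ have locally
bounded total mass. From \eqref{momid}, \eqref{tilde} and \eqref{null} we obtain, for compactly
supported $Z$,
\begin{equation}\label{limid}
\frac d{dt}\int\rho^2Z\cdot dJ_t=\int\rho\,(Y_Z\wedge W)\cdot dJ_t+\int\na Y_Z:d(S_t+p_tI).
\end{equation}

\smallskip\noindent
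\emph{Step 2: the stress.} For $X\in C_c^\infty(D;\RR^3)$, take $Z=X/\rho^2$, so that
$Y_Z=\rho^{-1}\curl X$. Then \eqref{limid} has the form \eqref{constraint}, with
$M_t=(S_t+p_tI)/\rho$. Subtracting a multiple of $I$ preserves the form given by Proposition
\ref{rigid}. So the density of $S_t\,dt$ with respect to $\rho\mu$ is
$\alpha(I-\tau\otimes\tau)+\beta\,\tau\otimes\tau$, and $\beta\ge0$ because $S_t\ge0$.

Integrate \eqref{lower} in time, with Fatou's lemma. This gives the inequality of measures
\[
(S_te\cdot e+S_te'\cdot e')\,dt\ge2\,(e\wedge e')\cdot\tau\,\rho\mu .
\]
We take densities for rational $e,e'$, and extend to all $e,e'$ by continuity. Choosing at each point
an orthonormal pair with $e\wedge e'=\tau$, we get $\alpha\ge1$. The singular part of $S_t\,dt$ is
nonnegative. Therefore $S_t\ge(I-\tau\otimes\tau)\rho|J_t|$ in $D$ for a.e.\ $t$.

In the same way, Lemma \ref{layer} gives $S_t\ge S_\pa$. These two lower bounds are carried by
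disjoint sets. Hence
\[
S_t=(I-\tau\otimes\tau)\,\rho|J_t|+S_\pa+R_t',\qquad R_t'\ge0 .
\]
Put $R_t=R_t'+p_tI$. By Lemma \ref{layer}, $S_\pa$ drops out of \eqref{limid}, which becomes
\eqref{weak}.

\smallskip\noindent
\emph{Step 3: the energy.} Conservation of $E_\eps$, together with \eqref{mbound} and with
\eqref{upto} for $Z=-b/2$, gives for every $t$
\begin{equation}\label{Glim}
\frac{G_\eps(u^\eps(t))}{\pi L}\to e_0+E_0+\frac12\int\rho^2b\cdot dJ_t .
\end{equation}
For a.e.\ $t$ this limit is at least the mass of $\frac12\tr S_t+p_t$, which is
\[
e_0+\int\rho\,d|J_t|+\tfrac12\|R_t'\|+p_t(\RR^3).
\]
Since $\|R_t\|=\|R_t'\|+3p_t(\RR^3)$, we obtain \eqref{enineq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{Glim} at $t=0$, every limit has $J_0=[\gamma_0]$ and $E_0=\cE([\gamma_0])$. By Proposition
\ref{ws} it equals $[\gamma_t]$, so the whole family converges. Since $\cE([\gamma_t])=E_0$, the
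second statement in \eqref{prepared} is \eqref{Glim}.

To construct data, close the arcs of $\gamma_0$ outside $\overline D$ so as to obtain a smooth link
$\Gamma$, and let $d=\dist(x,\Gamma)$. The Biot--Savart field of $2\pi[\Gamma]$ has circulations in
$2\pi\mathbb Z$. It is therefore the gradient of a phase $\vartheta$ defined modulo $2\pi$ outside
$\Gamma$, and $|\na\vartheta|=1/d+O(|\log d|)$ near $\Gamma$. Put
\[
u_0^\eps=\min\big(\sqrt{\rho_+},\eps^{-1/3}\rho_+\big)\,\min(d/\eps,1)\,e^{i\vartheta}.
\]
Then $j(u_0^\eps)/\rho\to\na\vartheta$ in $L^1_{\rm loc}(D)$, so $J(u_0^\eps)\to[\gamma_0]$. The
potential energy is $O(1)$. Half the Dirichlet integral of the first factor is $\pi Le_0+O(1)$, by
the coarea formula, and that of the second is $O(1)$. The phase contributes at most
$\pi L\int_{\gamma_0}\rho\,d\ell+O(1)$. Hence
\[
G_\eps(u_0^\eps)\le\pi L\Big(e_0+\int_{\gamma_0}\rho\,d\ell\Big)+O(\sqrt L).
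\]
Lemmas \ref{vort} and \ref{layer} give the matching lower bound.
\end{proof}

This construction works equally for arcs that are only transversal to $\pa D$.

\section{The case of strong confinement in one direction}\label{sec:flat}

We finally let $a_3=\delta^{-2}$ with $0<\delta\le1$, and keep $a_1,a_2$ and $\Omega$ fixed. As in
\cite{MS}, the axis of rotation need not be the direction of confinement. Write $x=(x',x_3)$ and
\[
H(x')^2=1-a_1x_1^2-a_2x_2^2,\qquad\text{so that}\qquad \rho=H^2-x_3^2/\delta^2 .
\]
The condensate has half-thickness $\delta H$ and column density $\frac43\delta H^3$. The reduced
model is the point vortex law
\begin{equation}\label{point}
\dot q=\Big(\frac{\Omega_3}{a_1+a_2}-\frac3{2H(q)^2}\Big)\,e_3\wedge\na H^2(q),\qquad q(0)=q_0,
\end{equation}
where $H^2(q_0)>0$. It conserves $H(q)$, so its solution is global.

\begin{theorem}\label{flat}
Let $\gamma_0$ be the vertical chord of $D$ through $(q_0,0)$, oriented upwards. Let $u_0^\eps$
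satisfy \eqref{prepared} at $t=0$ for this chord, and let $J_t$ be any limit given by Theorem
\ref{main}{\rm(ii)}. For every $T>0$ there is $C_T$, independent of $\delta$, such that for all
$t\in[0,T]$
\begin{gather*}
\int\big(|x'-q(t)|^2+|\tau-e_3|^2\big)\rho\,d|J_t|\le C_T\,\delta^3,\\
\Big|\int\rho\,d|J_t|-\frac43\delta H(q_0)^3\Big|\le C_T\,\delta^2 .
\end{gather*}
\end{theorem}

Thus, in mean square, the vortex stays within $O(\delta)$ of the vertical line through $q(t)$, in
position and in direction. The limit $\eps\to0$ is taken first here. For $q_0\ne0$ the chord is not
orthogonal to $\pa D$, so the result relies on weak solutions. For $\Omega=0$, the planar cubic
equation with density $H^2$ leads to \eqref{point} with $1$ in place of $3/2$, see \cite{JS2d}. So
the planar cubic model, which is justified in \cite{MS} for weak interaction, gives the wrong
precession speed in the present regime. The factor $3/2$ is the one predicted in \cite{SF}.

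\begin{proof}
Constants below do not depend on $\delta$. By \eqref{Glim}, $E_0=\cE([\gamma_0])$. Write
$b=b_3e_3+b'$. From the definition of $b$, we have $|b'|\le C\delta^2$ and $|\na W|\le C$. Set
\[
\sigma^2=|x'-q(t)|^2+|\tau-e_3|^2,\qquad \mathcal M=\int\rho\,d|J_t|,\qquad
\mathcal I=\int\sigma^2\rho\,d|J_t|+\|R_t\| .
\]
Lemma \ref{rel} with $\xi=0$ gives $F\ge\mathcal M+\frac13\|R_t\|$, $|F'|\le CF$ and
$F(0)=\frac43\delta H(q_0)^3$. Hence $\mathcal M\le C_T\delta$.

Where $H^2>0$, let $\eta=e_3-x_3\na\log H$ and $z=x_3/(\delta H)$. Then $\eta=\delta H\na z$ is normal
on $\pa D$, and $\rho H^{-3}\eta=\delta\na(z-z^3/3)$ is a gradient. So, for smooth $f(t,x)$ with
compact support in $\{H^2>0\}$, the field $\xi=f\eta$ is allowed in Lemma \ref{rel}, and
\begin{equation}\label{Yflat}
Y=\rho^{-1}\curl(\rho f\eta)=H^{-3}\na(H^3f)\wedge\eta .
\end{equation}
We choose $f$ independent of $\delta$. For $|x_3|\le1$ we take it independent of $x_3$, equal to $1$
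at $x'=q(t)$, and such that $0\le f\le1-c|x'-q(t)|^2$ on $\{H^2>0\}$.

We repeat the proof of Lemma \ref{rel} with $b_3e_3$ in place of $b$ in the definition of $F$, and
with $U=Y+b_3e_3\wedge\na H^2$. Then $F(0)=0$, and $U$, $k$, $\cA$ do not depend on $\delta$. Two new
terms appear. In \eqref{Flow} it is $-\frac12\int\rho^2b'\cdot dJ_t$. In \eqref{Fder} it is
$-\int\rho\,\big(U\wedge(b'\wedge\na\rho)\big)\cdot dJ_t$, where
\[
\rho\,U\wedge(b'\wedge\na\rho)=-\rho^2(\dv U)\,b'+\tfrac12\rho^2\na(U\cdot b')
-\tfrac12\na(\rho^2U\cdot b').
\]
By \eqref{null}, both terms are $O(\delta^2\mathcal M)=O(\delta^3)$.

By \eqref{Yflat} and \eqref{point}, at $x=(q(t),0)$ we have $U=(\dot q,0)$, and $\pa_3U$ is parallel
to $e_3$. So $\cA$ is tangent to $\cZ=\{(t,(q(t),0),\lambda e_3):\lambda>0\}$. The function
\[
k=|\tau|-f\,(\tau_3-x_3\,\tau\cdot\na\log H)
\]
and its differential vanish on $\cZ$. For $x\in D$ and $|\tau|=1$ we have $|x_3|\le\delta$, and so
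\eqref{second} and the choice of $f$ give
\[
|\cA k|+|k|\le C(\sigma^2+\delta^2),\qquad k\ge c\sigma^2-C\delta^2 .
\]
Therefore $F\ge c\,\mathcal I-C\delta^3$ and $|F'|\le C(\mathcal I+\delta^3)$. Gronwall's lemma yields
$\mathcal I\le C_T\delta^3$ for a.e.\ $t$. This gives the first estimate for a.e.\ $t$. It extends to
all $t$ by lower semicontinuity, since $|\tau-e_3|^2=2(|\tau|-\tau_3)$ for unit $\tau$. So does the
bound on $\mathcal M$.

For the second estimate, take $f=H^{-3}\varphi$, with a cutoff $\varphi$ equal to $1$ for $x'$ near
$q(t)$ and $|x_3|\le1$. In $D$, both $\pa_t\xi$ and the field \eqref{Yflat} then vanish near
$x'=q(t)$. By \eqref{weak}, used as in the proof of Lemma \ref{rel},
$|\frac d{dt}\int\rho\,\xi\cdot dJ_t|\le C\mathcal I$. Hence
\[
\int\rho\,\xi\cdot dJ_t=\tfrac43\delta+O(\delta^3).
\]
On the other hand, $|\xi\cdot\tau-H(q_0)^{-3}|\le C(\sigma+\delta)$ in $D$. By the Cauchy--Schwarz
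inequality, the left-hand side is $H(q_0)^{-3}\mathcal M+O(\delta^2)$, and the estimate follows.
\end{proof}

\end{document}
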